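\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}

\title{The Willmore problem for non-orientable surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed non-orientable surface we compute the infimum of the Willmore energy among its immersions into $\R^3$, and we decide whether it is attained. When the Euler characteristic is odd, the infimum is $12\pi$ and is attained. The minimizers are inversions of new complete minimal surfaces with three planar ends, found by a finite-dimensional reduction near a degenerating family of projective planes. When the Euler characteristic is even, the infimum is $8\pi$ and is not attained. In particular Lawson's Klein bottle is not a minimizer. By comparing it with degenerating Klein bottles, we show that its regular homotopy class nevertheless contains a surface of least energy.
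\end{abstract}

\begin{center}
{\bf AMS subject classification:} 49Q10, 53A10, 53C42, 57R42.
\end{center}

\section{Introduction}

This paper solves the minimization problem for the Willmore energy of closed non-orientable surfaces of prescribed topological type in $\R^3$. The answer depends only on the parity of the Euler characteristic.

For a smooth immersion $f:\Sigma\to\R^3$ of a closed connected surface, the \emph{Willmore energy} is
\[
W(f):=\frac14\int_\Sigma H^2\,d\sigma ,
\]
where $H$ is the sum of the principal curvatures. No orientation is needed, and round spheres have energy $4\pi$. The energy is M\"obius invariant. Its critical points solve $\Delta H+|\mathring A|^2H=0$, with $\mathring A$ the trace-free part of the second fundamental form $A$. The \emph{Willmore problem} for $\Sigma$ asks for the infimum of $W$ over all immersions of $\Sigma$, and whether some immersion realizes it.

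Minimizers exist for all orientable surfaces. This is due to Simon \cite{Si} for tori and to Bauer-Kuwert \cite{BK} in higher genus; later proofs were given by Kuwert-Li \cite{KL} and Rivi\`ere \cite{Riv3}. Marques-Neves \cite{MN} showed that the minimum for tori is $2\pi^2$. The existence theory works below the level $8\pi$, where surfaces are embedded by the Li-Yau inequality \cite{LY}.

Let $N_h$ be the connected sum of $h\ge1$ projective planes, so that $\chi(N_h)=2-h$, and set
\[
\beta_h:=\inf\{W(f)\;:\;f:N_h\to\R^3 \text{ a smooth immersion}\}.
\]
Since $N_h$ does not embed in $\R^3$, one has $\beta_h\ge8\pi$, and the above theory does not apply. For odd $h$, Banchoff's triple point theorem \cite{Ba} even gives $\beta_h\ge12\pi$. Kusner \cite{Ku1,Ku2} and Bryant \cite{Br2} proved that $\beta_1=12\pi$ is attained, by inverting minimal projective planes with three planar ends, and Bryant classified the minimizers. In \cite{Ku2} Kusner bounded the infimum from above in every regular homotopy class. He also proposed Lawson's Klein bottle $\tau_{2,1}$ \cite{La}, whose energy is about $9.69\pi$, as the minimizer for $h=2$ (see also the introduction of \cite{BHM}). A minimal Klein bottle with four planar ends was found by Kusner-Schmitt \cite{KuSc}.

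In higher codimension non-orientable surfaces can have energy less than $8\pi$, and more is known. Breuning-Hirsch-M\"ader-Baumdicker \cite{BHM} obtained minimizing Klein bottles in $\R^n$, $n\ge4$, and Bernstein-Ketover \cite{BeKe} recently treated all odd $h$ for $n\ge4$. In $\R^3$, as far as we know, neither the value of $\beta_h$ nor the existence of a minimizer had been settled for any $h\ge2$.

\medskip
\noindent Our main result answers both questions for every $h$.

\begin{thm}\label{t:1}
{\rm (i)} If $h$ is odd, then $\beta_h=12\pi$, and the infimum is attained by a real-analytic immersion. More precisely, there is a complete minimal immersion into $\R^3$ of $N_h$ minus three points, with three embedded planar ends, and its inversion is a minimizer.

\noindent{\rm (ii)} If $h$ is even, then $\beta_h=8\pi$, and the infimum is not attained.
\end{thm}

Together with \cite{Si,BK}, this completes the existence theory for closed surfaces in $\R^3$.

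\begin{cor}
A closed connected surface has an immersion into $\R^3$ of least Willmore energy if and only if it is orientable or has odd Euler characteristic.
\end{cor}

\begin{rem}\label{r:many}
For each odd $h\ge3$ we obtain infinitely many minimizers which are pairwise not M\"obius equivalent (see Remark \ref{r:pfmany}).
\end{rem}

By Theorem \ref{t:1}, $\tau_{2,1}$ does not minimize among all Klein bottles. The competitors, however, are not regularly homotopic to it. According to Pinkall \cite{Pi}, there are three immersed Klein bottles up to regular homotopy and reparametrization. Two of them, which we call \emph{twisted}, are mirror images of each other; Subsection \ref{ss:twist} contains a direct definition. Lawson's surface is twisted.

\begin{thm}\label{t:2}
The infimum of $W$ among twisted Klein bottles in $\R^3$ is attained by a smooth immersion, and lies in $(8\pi,W(\tau_{2,1})]$. Among untwisted Klein bottles the infimum is $8\pi$ and is not attained.
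\end{thm}

\begin{rem}
We do not decide whether $\tau_{2,1}$ is the twisted minimizer. For $h\ge3$ we minimize over the topological type, and not over each regular homotopy class.
\end{rem}

We now describe the main ideas and the plan of the paper. The strategy has parallels in the work of Ikoma-Malchiodi-Mondino \cite{IMM} on Willmore tori in Riemannian manifolds. They study a non-compact family of minimizers near its degenerate end, where the surfaces resemble a sphere with a small handle. They reduce their problem to finitely many parameters, and they decide existence by comparing symmetric surfaces with degenerating ones. We use a reduction for odd $h$ and a comparison for even $h$.

Section \ref{s:prel} collects known facts. In Section \ref{s:red} we start from minimizing projective planes which degenerate to a triply covered sphere. Before inversion, these are close to a triple plane with two branch points, resolved by a small Enneper surface and by a small copy of Meeks' M\"obius strip \cite{Me}. The distance between two of the three sheets has a critical point, and near it we insert $(h-1)/2$ catenoidal necks. The Weierstrass representation plays the role of the auxiliary equation in the Lyapunov-Schmidt method, and leaves finitely many period conditions. In Section \ref{s:exp} we expand the periods. They balance when the necks lie at the rescaled zeros of a Hermite polynomial. Producing minimal surfaces from balanced configurations of necks is an idea of Traizet \cite{Tr}, and Hermite polynomials occur in a related problem in Traizet-Weber \cite{TW}.

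Section \ref{s:exp} also contains the energy of degenerating surfaces. Two spheres joined by small necks have energy close to $8\pi$, as observed by K\"uhnel-Pinkall \cite{KP}. Moreover the $L^2$ norm of $A$ does not prevent a tangent plane from turning slowly across many scales (see Toro \cite{To} and M\"uller-\v Sver\'ak \cite{MS}). We use this to turn one sheet upside down, which makes the surface non-orientable. For twisted Klein bottles, a parity argument added to the analysis of \cite{KL} shows instead that degeneration costs at least $12\pi$. The theorems are proved in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prel}

\subsection{Inverted surfaces with planar ends}

Let $f$ be an immersion of a closed surface $\Sigma$, let $x_0\in\R^3$ have exactly $d$ preimages, and put $X=(f-x_0)/|f-x_0|^2$. Then (see \cite{Ku2,BK})
\begin{equation}\label{eq:inv}
W(f)=4\pi d+W(X).
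\end{equation}
Indeed $\frac14H^2=\frac12|\mathring A|^2+K$, the density $|\mathring A|^2d\sigma$ is conformally invariant, and the total Gauss curvature of $X$ is $2\pi\chi(\Sigma)-4\pi d$.

A minimal immersion $X$ has an \emph{embedded planar end} at a puncture if, in a conformal coordinate $z$ centred there,
\[
X=\Re\big(v/z+Y(z)\big),\qquad v\in\C^3\setminus\{0\},\quad v\cdot v=0,
\]
with $Y$ holomorphic near $0$. The next fact goes back to Bryant \cite{Br1}.

\begin{lem}\label{l:inv}
Let $X$ be a minimal immersion of $\Sigma$ minus $d$ points, with embedded planar ends, which omits the origin. Then $X/|X|^2$ extends to a real-analytic immersion of $\Sigma$ with energy $4\pi d$.
\end{lem}

\begin{proof}
At an end, the functions
\[
|z|^2X=\Re(v\bar z)+|z|^2\Re Y,\qquad
|z|^2|X|^2=\tfrac12|v|^2+2\Re(v\bar z)\cdot\Re Y+|z|^2|\Re Y|^2
\]
are analytic. So is their quotient, whose differential $z\mapsto2\Re(v\bar z)/|v|^2$ at $0$ is injective. The energy is given by \eqref{eq:inv}.
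\end{proof}

\subsection{Basic properties of the Willmore functional}

The following lower bounds are essentially contained in \cite{LY,Ku2}. We include the proof.

\begin{pro}\label{p:lower}
Every immersion $f$ of $N_h$ satisfies $W(f)>8\pi$. If $h$ is odd, then $W(f)\ge12\pi$.
\end{pro}

\begin{proof}
By \cite{Ba}, the number of triple points of a generic immersion is congruent to the Euler characteristic modulo $2$. Generic immersions are dense in $C^\infty$, so the second claim follows from \eqref{eq:inv}.

Since $f$ is not an embedding, \eqref{eq:inv} gives $W(f)\ge8\pi$. Suppose that equality holds. Inverting at a double point we get a connected minimal surface $X$ with two ends. Each end is a graph of bounded height over the corresponding tangent plane of $f$.

If the two planes agree, the height is a bounded harmonic function on a punctured closed surface, hence constant. If they differ, the two sheets of $f$ cross along a curve, so $X$ has a double point. As $X$ has density $2$ at infinity, the monotonicity formula shows that it is a cone with vertex at that point. Being smoothly immersed, it is flat near the vertex, and hence everywhere by analyticity. In both cases $X$ lies in a plane. Thus $f$ is a covering of a round sphere, which is impossible for $N_h$.
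\end{proof}

We shall also use three consequences of Simon's monotonicity formula \cite{Si}. For a closed immersed surface, all $\rho>0$, all $x\in\R^3$ and all $x_0$ on the surface, one has
\begin{equation}\label{eq:mono}
\mathrm{Area}(B_\rho(x))\le C\,W(f)\rho^2,\qquad
\rho^{-2}\mathrm{Area}(B_\rho(x_0))+\int_{f^{-1}(B_\rho(x_0))}H^2d\sigma\ge C^{-1},
\end{equation}
with a universal constant $C$. If $\Sigma'$ is compact with boundary and $x_0\in f(\Sigma')\setminus f(\partial\Sigma')$, then (see \cite{Riv2})
\begin{equation}\label{eq:monob}
4\pi\le W(f|_{\Sigma'})+2\int_{\partial\Sigma'}\frac{ds}{|f-x_0|}.
\end{equation}

\subsection{Twisted curves and weak immersions}\label{ss:twist}

This subsection is needed only for Theorem \ref{t:2}.

Let $f$ be an immersion and $c$ a closed regular two-sided curve. Apply $df$ to the tangent of $c$ and to a transverse vector field, orthonormalize, and add the cross product. This gives a loop in $SO(3)$. We call $c$ \emph{twisted} if the loop is contractible, and \emph{untwisted} otherwise. This type is invariant under regular homotopies of $c$ and of $f$. It is also M\"obius invariant, because $\R^3$ minus a point is simply connected.

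\begin{lem}\label{l:twist}
A curve bounding a disk or a M\"obius band is untwisted. For the map $z\mapsto z^\mu\in\C\subset\R^3$, the unit circle is twisted if and only if $\mu$ is even.
\end{lem}

\begin{proof}
For $z^\mu$ the frame makes $\mu$ full turns, and around a small disk it makes one. The boundary of a M\"obius band is regularly homotopic to its core run twice. Along the core, the frame goes from $F$ to $F\,\mathrm{diag}(1,-1,-1)$. Both lifts of this half turn to $SU(2)$ have square $-1$, so the doubled loop is not contractible.
\end{proof}

Every conformal Klein bottle has the form
\begin{equation}\label{eq:klein}
K(\ell,\ell')=\R^2\big/\big\langle (x,y)\mapsto(x+\ell,-y),\ (x,y)\mapsto(x,y+\ell')\big\rangle .
\end{equation}
Its two-sided non-separating simple closed curves are all isotopic to the circles $\{x=\text{const}\}$. An immersed Klein bottle is called \emph{twisted} if these curves are twisted.

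A \emph{weak immersion} is a Lipschitz map of class $W^{2,2}$ whose induced metric is uniformly equivalent to a smooth one. Since $df$ has vanishing mean oscillation, the mollifications of $f$ are eventually immersions with uniformly equivalent metrics. They converge in $W^{2,2}$, so their energies tend to $W(f)$.

Consider an annulus foliated by parallel closed curves. For a weak immersion, $df$ is continuous and injective along almost every leaf, so that leaf has a type. Suppose that weak immersions $f_n$ converge weakly in $W^{2,2}$ to a weak immersion $f$. By Fatou's lemma and Rellich's theorem, on almost every leaf some subsequence of $df_n$ converges uniformly to $df$. Applied to mollifications, this shows that almost all leaves have the same type, namely that of the mollified maps. In general it shows that \emph{the type passes to weak limits}.

We quote the following results. Here $D$ is the unit disk and $e^{2u}|dz|^2$ is the metric induced by a conformal map $f$.

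\begin{pro}\label{p:known}
{\rm (a) (\cite{He,MS,KL})} There are $\e_0,C>0$ such that, if $f:D\to\R^3$ is a conformal immersion with $\int|A|^2d\sigma\le\e_0$, then $u$ is the sum of a harmonic function and a function $v$ with $\|v\|_{L^\infty}+\|\nabla v\|_{L^2}\le C$.

\noindent{\rm (b) (\cite{MS,KL})} Let $f$ be locally a conformal weak immersion of $D\setminus\{0\}$, with finite area and $\int|A|^2d\sigma<\infty$. Then $f\in W^{2,2}_{\rm loc}(D)$, and $u-(\mu-1)\log|z|\in C^0\cap W^{1,2}_{\rm loc}(D)$ for an integer $\mu\ge1$, the multiplicity. For a conformal map of a closed surface with finitely many such points, $W(f)\ge4\pi\sum_{f(p)=x_0}\mu(p)$ for every $x_0\in\R^3$.

\noindent{\rm (c) (\cite{Riv1,Riv3})} A conformal weak immersion which is critical for $W$ under smooth variations is smooth.
\end{pro}

In case (b), the maps $\rho^{-\mu}(f(\rho z)-f(0))$ subconverge weakly in $W^{2,2}_{\rm loc}(\C\setminus\{0\})$ as $\rho\to0$. The limit has $A=0$ and $e^u=\text{const}\cdot|z|^{\mu-1}$, so it is $z^\mu$ up to a similarity. By Lemma \ref{l:twist},
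\begin{equation}\label{eq:parity}
\text{the circles around a puncture are twisted if and only if $\mu$ is even.}
\end{equation}

\section{Finite-dimensional reduction}\label{s:red}

Fix $h=2m+1$ with $m\ge0$. We first write down a family of Weierstrass data which almost close up. We then reduce Theorem \ref{t:1} (i) to $4m+5$ real equations in as many unknowns.

\subsection{Approximate solutions: triple planes with small necks}

For a meromorphic function $\varphi$ we write $\varphi^*(\zeta)=\ov{\varphi(\bar\zeta)}$. Given complex numbers $a,b,k$ and $p_j,\e_j$, $1\le j\le m$, set
\[
Q=(\zeta-a)\prod_{j=1}^m(\zeta-p_j-\e_j)(\zeta-\bar p_j+\bar\e_j),\qquad
B=(\zeta-b)(1-k\zeta),\qquad E=1-\zeta^3 .
\]
These numbers will depend on a small $r>0$. Put
\[
\theta=e^{i\pi/3},\quad \omega=\theta^2,\quad s=2^{-1/3},\qquad
\tau=(\log r^{-2})^{-1/2},\quad \lambda=r^2\tau^{3/2}.
\]
Note that $\tau\to0$, and that $r=o(\tau^N)$ for every $N$. We take
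\begin{equation}\label{eq:par}
\begin{gathered}
a=(1-2i)r+\lambda\alpha_1,\qquad b=ir+\lambda\alpha_2,\qquad k=-(1+2i)r^2+\lambda\alpha_3,\\
p_j=\theta(s+\tau q_j),\qquad \e_j=-\theta r^2\tau^2\nu_j .
\end{gathered}
\end{equation}
Here $\alpha_1$ is real, while $\alpha_2,\alpha_3,q_j,\nu_j$ are complex. The unknown is $\xi=(\alpha,q,\nu)\in\R^{4m+5}$.

On the convex set $\{q_1<\dots<q_m\}\subset\R^m$, the function
\[
V(q)=2s\sum_jq_j^2-\sum_{j<l}\log(q_l-q_j)
\]
has compact sublevels and positive definite Hessian. Let $q^0$ be its minimum point. (By a classical result of Stieltjes, the numbers $2\sqrt s\,q_j^0$ are the zeros of the $m$-th Hermite polynomial.) Define $\xi^0$ by
\[
\alpha=0,\qquad q=q^0,\qquad \nu_1=\dots=\nu_m=\nu_*:=\frac{3\sqrt3}{2s}.
\]
From now on $\xi$ varies in a fixed small closed ball $\mathcal B$ around $\xi^0$. All estimates are uniform on $\mathcal B$ as $r\to0$. For small $r$ we have $k\ne0$, and the polynomial $QQ^*BB^*E$ has only simple zeros.

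Let $\widetilde\Sigma$ be the compact Riemann surface
\[
y^2=Q(\zeta)/Q^*(\zeta).
\]
It is a double cover of the $\zeta$-sphere with $4m+2$ branch points, so it has genus $2m$. The map $I(\zeta,y)=(\bar\zeta,-1/\bar y)$ is an anti-holomorphic involution without fixed points. Hence $\widetilde\Sigma/I$ is non-orientable with Euler characteristic $1-2m$, that is, $\widetilde\Sigma/I=N_h$. Define
\[
\eta=\frac{yB^2}{E^2}\,d\zeta,\qquad \eta'=\frac{(B^*)^2}{yE^2}\,d\zeta,\qquad
\vartheta=\frac{BB^*}{E^2}\,d\zeta,\qquad
\Phi=\Big(\frac{\eta'-\eta}2,\ \frac{i(\eta'+\eta)}2,\ \vartheta\Big).
\]
We have $\eta\eta'=\vartheta^2$, $I^*\eta=-\ov{\eta'}$ and $I^*\vartheta=\bar\vartheta$. Therefore
\begin{equation}\label{eq:null}
\Phi\cdot\Phi=0,\qquad I^*\Phi=\bar\Phi .
\end{equation}
The form $\Phi$ has double poles at the six points over $1,\omega,\bar\omega$. \emph{Elsewhere it is holomorphic and has no zeros.} Indeed, at a zero of $Q$ the function $y$ is a local coordinate and $d\zeta/y$ is regular and non-zero, so $\eta'\neq0$ there. The zeros of $Q^*$ are symmetric to these. Over $\zeta=\infty$ all three forms are regular and non-zero, because $B$ has degree two. At the remaining points we use that $B$ and $B^*$ have no common zero.

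Consider the $2m+1$ disjoint slits
\[
\gamma_0=[a,\bar a],\qquad \gamma_j=[p_j-\e_j,p_j+\e_j],\qquad \bar\gamma_j\qquad(1\le j\le m),
\]
and let $\Omega$ be their complement in the $\zeta$-sphere. We identify $\Omega$ with the sheet of $\widetilde\Sigma$ on which $y(\infty)=1$. There $y^*=1/y$. For $1\le j\le m$ put
\[
w_j=\frac12\log\frac{\zeta-p_j-\e_j}{\zeta-p_j+\e_j},
\]
using the principal branch. This function is holomorphic off $\gamma_j$, with $|\Im w_j|<\pi/2$. For $|\zeta-p_j|\ge2|\e_j|$,
\begin{equation}\label{eq:wj}
w_j=-\frac{\e_j}{\zeta-p_j}+O\Big(\frac{|\e_j|^3}{|\zeta-p_j|^3}\Big).
\end{equation}

\begin{lem}\label{l:app}
On the part of $\Omega$ where $\frac12\le|\zeta|\le2$ we have $BB^*=\zeta^2+O(r^2)$, $\eta=e^w\vartheta$ and $\eta'=e^{-w}\vartheta$, with
\[
w=w_0+\sum_{j=1}^m(w_j-w_j^*)+O(\lambda),\qquad w_0:=2ir^2(\zeta^{-2}+2\zeta).
\]
The remainder $O(\lambda)$ is holomorphic on the whole annulus.
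\end{lem}

\begin{proof}
The first claim holds because $\Re b$, $|b|^2$ and $k$ are $O(r^2)$. Since $e^w=yB/B^*$, we may take for $w-\sum(w_j-w_j^*)$ the function
\[
\frac12\log\frac{\zeta-a}{\zeta-\bar a}+\log\frac{\zeta-b}{\zeta-\bar b}+\log\frac{1-k\zeta}{1-\bar k\zeta}
=-\frac{i\Im(a+2b)}{\zeta}-\frac{i\Im(a^2+2b^2)}{2\zeta^2}-2i\zeta\Im k+O(r^3).
\]
By \eqref{eq:par}, the three imaginary parts equal $0$, $-4r^2$ and $-2r^2$ up to $O(\lambda)$.
\end{proof}

Thus $w$ is small away from the slits and from $0,\infty$. There $\Re\int\Phi$ is close to a plane, covered three times by the function $\frac13(1-\zeta^3)^{-1}$.

\subsection{Reduction to a finite-dimensional problem}

Let $\Gamma_j$ be the segment from the real point $s$ to $p_j+\e_j$. It lies in $\{\frac12<|\zeta|<\frac9{10}\}$, and its direction makes an angle close to $\pi/3$ with the line $\theta\R$. We take $\mathcal B$ small enough that, for small $r$, the following holds. The segment $\Gamma_j$ meets $\gamma_j$ only at its endpoint, at an angle bounded away from $0$ and $\pi$, and it stays at distance at least $c\tau$ from the other slits, for some $c>0$.

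We write $\oint_S$ for the integral over a small positively oriented loop in $\Omega$ around a slit or a point $S$. Set
\[
\Theta=\eta-\ov{\eta'} .
\]

\begin{pro}\label{p:red}
Let $r$ be small, and suppose that $\xi\in\mathcal B$ solves
\begin{gather}
\oint_{\gamma_0}\eta=0,\qquad \Res_1\eta=0,\qquad \Im\Res_\omega\vartheta=0,\label{eq:P1}\\
\oint_{\gamma_j}\Theta=0,\qquad\int_{\Gamma_j}\Theta=0\qquad(1\le j\le m).\label{eq:P2}
\end{gather}
Then $X=\Re\int\Phi$ is a complete minimal immersion of $N_h$ minus three points, with embedded planar ends.
\end{pro}

\begin{proof}
{\bf Step 1:} {\sl $X$ is single valued.} We have $dX_3=\Re\vartheta$ and $d(X_1+iX_2)=-\Theta/2$. The form $\vartheta$ is a real rational form in $\zeta$. By \eqref{eq:P1} all its residues are real, so $\Re\vartheta$ is exact.

Let $\kappa(\zeta)=\bar\zeta$. On $\Omega$ we have $\Theta=\eta-\kappa^*\eta$. Hence, for each slit or pole $S$,
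\[
\oint_S\Theta=\oint_S\eta+\oint_{\bar S}\eta .
\]
By hypothesis this vanishes when $S$ is a slit or $S=1$. The residue theorem for $\eta$ on $\Omega$ then gives
\begin{equation}\label{eq:resom}
\Res_\omega\eta+\Res_{\bar\omega}\eta=0,
\end{equation}
so it also vanishes for $S=\omega,\bar\omega$. Thus $\Theta=dZ$ on $\Omega\setminus\{1,\omega,\bar\omega\}$. Since $\kappa^*\Theta=-\Theta$, we may normalize $Z$ so that $Z\circ\kappa=-Z$. In particular $Z(s)=0$.

The function $Z$ extends continuously to the two banks of each slit, with values $Z_\pm$ which agree at the endpoints. As $\Theta$ changes sign across the slit, $Z_++Z_-$ is constant along it. Consequently $Z$ takes the same value at both endpoints. This value is zero: for $\gamma_0$ because $Z(\bar a)=-Z(a)$, for $\gamma_j$ by \eqref{eq:P2}, and for $\bar\gamma_j$ by symmetry. So $Z_+=-Z_-$ on all slits. The functions $Z$ on $\Omega$ and $-Z$ on the other sheet therefore join to a primitive of $\Theta$ on $\widetilde\Sigma$ minus the six poles.

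By \eqref{eq:null}, and since $\Phi$ has no zeros, $X$ is a conformal minimal immersion and $X\circ I-X$ is constant. The constant is zero because $I$ is an involution. Hence $X$ descends to $N_h$ minus three points.

\medskip\noindent
{\bf Step 2:} {\sl The ends are planar.} We must show that $\Phi$ has no residues. At each pole, comparing Laurent coefficients in $\eta\eta'=\vartheta^2$ gives
\begin{equation}\label{eq:resrel}
e^{-w}\Res\eta+e^{w}\Res\eta'=2\Res\vartheta .
\end{equation}
Moreover $\Res_{\zeta}\eta'=\ov{\Res_{\bar\zeta}\eta}$. At $\zeta=1$ the residues of $\eta$ and $\eta'$ thus vanish, and so does that of $\vartheta$. The residues of $\vartheta$ at $\omega$ and $\bar\omega$ are real, equal, and add up to zero, so they vanish too. Now \eqref{eq:resom} and \eqref{eq:resrel} yield
\[
|\Res_\omega\eta|=|\Res_\omega\eta'|=e^{-2\Re w(\omega)}|\Res_\omega\eta| .
\]
By Lemma \ref{l:app} and \eqref{eq:wj}, $\Re w(\omega)=-3\sqrt3\,r^2+o(r^2)\ne0$. Hence all residues vanish on $\Omega$, and then also on the other sheet. The double poles of $\Phi$ give complete, embedded planar ends.
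\end{proof}

\section{Period and energy expansions}\label{s:exp}

We first compute the leading terms of the equations in Proposition \ref{p:red}. We then turn to the energy of degenerating surfaces with even Euler characteristic.

\subsection{Periods at the cross-cap and at the ends}

Since $E=(1-\zeta)(1+\zeta+\zeta^2)$, the equation $\Res_1\eta=0$ is equivalent to the vanishing of
\[
R:=\frac{(yB^2)'}{yB^2}(1)-2 .
\]

\begin{lem}\label{l:base}
As $r\to0$, uniformly on $\mathcal B$,
\[
\frac1{2\pi i\,r^2\lambda}\oint_{\gamma_0}\eta\to4i(\alpha_1-\alpha_2),\qquad
\frac R\lambda\to2(\alpha_2-\alpha_3),\qquad
\frac{\Im\Res_\omega\vartheta}{\lambda}\to-\frac{\sqrt3}9\Re(\alpha_2+\alpha_3).
\]
\end{lem}

\begin{proof}
Put $u=\zeta-\Re a$ and $\delta=\Re a-b=(1-i)r+\lambda(\alpha_1-\alpha_2)$. Since $\Im a=-2r$, on the circle $|\zeta|=3r$ we have
\[
\eta=(1+O(r^2))\,(u+\delta)^2\sqrt{\frac{u+2ir}{u-2ir}}\;du .
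\]
At infinity the square root equals $1+2ir/u-2r^2/u^2-4ir^3/u^3+O(u^{-4})$. Therefore
\[
\frac1{2\pi i}\oint_{\gamma_0}\eta=2ir\delta^2-4r^2\delta-4ir^3+O(r^5)
=2ir\big(\delta-(1-i)r\big)\big(\delta+(1+i)r\big)+O(r^5),
\]
which gives the first limit. Next,
\[
R=\frac{2b}{1-b}-\frac{2k}{1-k}+i\Im\frac a{1-a}+O(r^2\tau^2).
\]
Up to $O(r^3)$, the three terms on the right are
\[
2ir-2r^2+2\lambda\alpha_2,\qquad (2+4i)r^2-2\lambda\alpha_3,\qquad -2ir-4ir^2 .
\]
As $r^2\tau^2=o(\lambda)$, the second limit follows. Finally, the residue of $\zeta^lE^{-2}d\zeta$ at $\omega$ is $(l-2)\omega^{l+1}/9$. The coefficients of $1,\zeta,\zeta^3,\zeta^4$ in $BB^*$ are $|b|^2$, $-2\Re b$, $-2\Re k$, $0$, up to $O(r^4)$. Hence
\[
\Im\Res_\omega\vartheta=-\frac{\sqrt3}9\big(|b|^2+\Re b+\Re k\big)+O(r^4),
\]
and \eqref{eq:par} gives the third limit.
\end{proof}

\subsection{Periods at the necks}

In the notation of Lemma \ref{l:app},
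\begin{equation}\label{eq:Theta}
\Theta=2\Re(\sinh w\;\vartheta)+2i\Im(\cosh w\;\vartheta).
\end{equation}
So \eqref{eq:P2} amounts to four real equations for each neck. They have different orders of magnitude.

\begin{lem}\label{l:neck}
Let $c_0=4s^2/9$ and
\[
F_j(q,\nu)=12i\theta q_j+\sum_{l\ne j}\frac{\nu_l}{q_j-q_l}.
\]
As $r\to0$, uniformly on $\mathcal B$,
\begin{align}
\frac1{2\pi r^2\tau^2}\Re\oint_{\gamma_j}\sinh w\;\vartheta&\to c_0\Im\nu_j,&
\frac1{2\pi r^4\tau^3}\Im\oint_{\gamma_j}\cosh w\;\vartheta&\to-c_0\Re(\nu_jF_j),\label{eq:loop}\\
\frac1{r^2}\Re\int_{\Gamma_j}\sinh w\;\vartheta&\to c_0(\Re\nu_j-\nu_*),&
\frac1\tau\Im\int_{\Gamma_j}\cosh w\;\vartheta&\to-c_0\Im q_j.\label{eq:path}
\end{align}
\end{lem}

\begin{proof}
Fix $j$ and write $u=\zeta-p_j$, $\e=\e_j$, $\hat w=w-w_j$ and $\vartheta=P\,d\zeta$. With the branch $\sqrt{u^2-\e^2}\sim u$ at infinity,
\begin{equation}\label{eq:hyp}
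\cosh w_j=\frac u{\sqrt{u^2-\e^2}},\qquad \sinh w_j=\frac{-\e}{\sqrt{u^2-\e^2}} .
\end{equation}
For $\frac12\le|\zeta|\le\frac9{10}$ we have $P=P_0+O(r^2)$, where $P_0=\zeta^2(1-\zeta^3)^{-2}$. Since $\theta^3=-1$ and $s^3=\frac12$, we find $\theta P_0(\theta s)=-c_0$. Hence
\begin{equation}\label{eq:eP}
\e P(p_j)=c_0r^2\tau^2\nu_j\,(1+O(\tau)).
\end{equation}

\noindent{\bf Step 1:} {\sl The loops.} We have $w_0(\theta t)=2i\theta r^2(2t-t^{-2})$. This vanishes at $t=s$, with $t$-derivative $12i\theta r^2$. By Lemma \ref{l:app} and \eqref{eq:wj}, on a disk $|u|\le c\tau$ the function $\hat w$ is holomorphic and of size $O(r^2\tau)$, and
\begin{equation}\label{eq:what}
\hat w(p_j)=r^2\tau\,\big(F_j+O(\tau^{1/2})\big).
\end{equation}
Cauchy's estimate gives $\hat w'=O(r^2)$ on $\gamma_j$. For $\varphi$ holomorphic near $\gamma_j$, collapsing the contour onto the slit yields
\[
\frac1{2\pi i}\oint_{\gamma_j}\frac{\varphi\,du}{\sqrt{u^2-\e^2}}=\frac1\pi\int_0^\pi\varphi(p_j+\e\cos t)\,dt .
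\]
We combine this with \eqref{eq:hyp} and the addition formulas. Evaluating $\hat w$ and $P$ at $p_j+\e\cos t$, we obtain
\begin{align*}
\frac1{2\pi i}\oint_{\gamma_j}\sinh w\;\vartheta
&=\frac\e\pi\int_0^\pi(\cos t\,\sinh\hat w-\cosh\hat w)P\,dt=-\e P(p_j)+O(r^4),\\
\frac1{2\pi i}\oint_{\gamma_j}\cosh w\;\vartheta
&=\frac\e\pi\int_0^\pi(\cos t\,\cosh\hat w-\sinh\hat w)P\,dt=-\e P(p_j)\hat w(p_j)+O(r^4\tau^4).
\end{align*}
In the last line we used $\cosh\hat w=1+O(r^4)$ and $\int_0^\pi P\cos t\,dt=O(|\e|)$. Now \eqref{eq:loop} follows from \eqref{eq:eP} and \eqref{eq:what}.

\medskip\noindent{\bf Step 2:} {\sl The paths.} On $\Gamma_j$ we have $\hat w=w_0+O(r^2\tau)=O(r^2)$. If $t=|u-\e|$ is the distance from the endpoint, then $|u+\e|\ge c(t+|\e|)$. Thus
\[
\int_{\Gamma_j}|\sinh w_j|\,|d\zeta|\le C|\e|\log\frac1{|\e|}=O(r^2).
\]
Also $|\cosh w_j-1|=|\sinh w_j\tanh(w_j/2)|\le|\sinh w_j|$, because $|\Im w_j|<\pi/2$. The addition formulas therefore give
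\begin{align}
\int_{\Gamma_j}\cosh w\;\vartheta&=\int_{\Gamma_j}P_0\,d\zeta+O(r^2),\label{eq:c1}\\
\int_{\Gamma_j}\sinh w\;\vartheta&=\int_{\Gamma_j}\sinh w_j\;P\,d\zeta+\int_{\Gamma_j}w_0P_0\,d\zeta+O(r^2\tau).\label{eq:s1}
\end{align}
The primitive $\frac13(1-\zeta^3)^{-1}$ of $P_0$ is real at $s$ and at $\theta s$. So the imaginary part of \eqref{eq:c1} is $-c_0\tau\Im q_j+O(\tau^2)$, which is the second limit in \eqref{eq:path}.

In the first integral on the right of \eqref{eq:s1} we may replace $P$ by $P(p_j)$, with an error $O(|\e|)$. A primitive of $(u^2-\e^2)^{-1/2}$ is $\log(u+\sqrt{u^2-\e^2})$. Since $\tau^2\log(1/|\e|)\to1$, we get from \eqref{eq:eP}
\[
\int_{\Gamma_j}\sinh w_j\;P\,d\zeta=\e P(p_j)\log\frac1{|\e|}+O(|\e|)=c_0r^2\nu_j+o(r^2).
\]
Finally, $w_0P_0$ is the derivative of $2ir^2\zeta/(1-\zeta^3)$. Hence
\[
\Re\int_{\Gamma_j}w_0P_0\,d\zeta=-2r^2\Im\frac{2\theta s}3+o(r^2)=-\frac{2s}{\sqrt3}\,r^2+o(r^2).
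\]
As $c_0\nu_*=2s/\sqrt3$, this proves the first limit in \eqref{eq:path}.
\end{proof}

\subsection{Asymptotics of the Willmore functional on degenerating surfaces}

We begin with a degeneration whose energy tends to $8\pi$.

\begin{pro}\label{p:eight}
For each even $h\ge2$ there are immersions of $N_h$ with energy arbitrarily close to $8\pi$. For $h=2$ they can be taken untwisted.
\end{pro}

\begin{proof}
{\bf Step 1:} {\sl Turning a plane over.} Let $\Pi=\{x_3=0\}$, and let $\mathcal R_t$ be the rotation by the angle $t$ about the $x_1$-axis. Fix a smooth function $\phi$ which equals $\pi$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For large $T$ define
\[
G_T:\Pi\to\R^3,\qquad G_T(x)=\mathcal R_{\phi(T^{-1}\log|x|)}\,x .
\]
This map is the identity for $|x|\ge e^T$, and it is the reflection $(x_1,x_2)\mapsto(x_1,-x_2)$ of $\Pi$ for $|x|\le1$. In between, $dG_T$ is within $C/T$ of an isometry and $|\nabla^2G_T|\le C/(T|x|)$. So $G_T$ is an immersion and
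\[
W(G_T)\le\frac C{T^2}\int_1^{e^T}\frac{d\rho}\rho=\frac CT .
\]

\noindent{\bf Step 2:} {\sl Necks.} Suppose that two sheets both cover a flat disk, which we scale to have radius $1$. Let $\psi(\rho)$ be a cut-off function equal to $1$ for $\rho\le\frac12$ and to $0$ for $\rho\ge\frac34$. Replace the two disks by the smoothly immersed annulus
\[
x_3=\pm\,\psi(\rho)\,\epsilon\operatorname{arccosh}(\rho/\epsilon),\qquad\epsilon\le\rho\le1 .
\]
It is a catenoid for $\rho\le\frac12$, so its energy is $O(\epsilon^2\log^2\epsilon)$. Across the neck, the upward normal of one sheet continues to the downward normal of the other.

\medskip\noindent{\bf Step 3:} {\sl Conclusion.} Take the two sheets $\mathrm{id}_\Pi$ and $G_T$. Join them by one neck in $\{|x|<1\}$ and by $h/2$ disjoint necks in $\{|x|>e^T\}$. A continuous normal of $G_T$ points in opposite directions in these two regions, while that of $\mathrm{id}_\Pi$ does not. The resulting connected surface $X$ is therefore non-orientable.

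Both ends of $X$ coincide with $\Pi$ outside a compact set. Hence its inversion about a point off $X$ closes up to a smooth immersion $f$ of a surface with Euler characteristic $4-2(1+h/2)=2-h$. By \eqref{eq:inv},
\[
W(f)=8\pi+W(X)\le8\pi+C/T+Ch\,\epsilon^2\log^2\epsilon .
\]
We let $T\to\infty$ and $\epsilon\to0$. A planar circle around a neck is two-sided, non-separating and untwisted, which proves the last claim.
\end{proof}

Twisted Klein bottles cannot degenerate in this way.

\begin{pro}\label{p:twelve}
Let $f_n$ be twisted immersed Klein bottles with $\sup_nW(f_n)<12\pi$. Then there is a twisted conformal weak immersion $f$ of a flat Klein bottle with $W(f)\le\liminf_nW(f_n)$.
\end{pro}

\begin{proof}
We may assume that $W(f_n)$ converges and that $f_n$ is conformal on $K_n=K(\ell_n,\ell_n')$, see \eqref{eq:klein}, with $\min(\ell_n,\ell_n')=1$. We pass to subsequences without comment. Pointed at the origin, $K_n$ converges to a flat surface $K_\infty$. This is a Klein bottle, an open M\"obius strip (if $\ell_n'\to\infty$), or the cylinder $\R\times\R/\Z$ (if $\ell_n\to\infty$).

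\medskip\noindent{\bf Step 1:} {\sl A non-constant limit.} Here we follow \cite{KL,KS}. By Gauss-Bonnet, $\int|A_n|^2d\sigma_n=4W(f_n)$ is bounded. So there is a finite set $S\subset K_\infty$ such that every other point has a neighbourhood on which Proposition \ref{p:known} (a) applies for all large $n$.

Let $e^{2u_n}$ be the conformal factor. By the Gauss equation, $\Delta u_n$ is bounded in $L^1$. The orientation cover of $K_n$ is a rectangular torus whose shorter side lies in $[1,2]$. The gradient of its Green function is therefore at most $C(1+\mathrm{dist}^{-1})$, with $C$ independent of $n$. Thus $\nabla u_n$ is bounded in $L^1_{\rm loc}$. By Proposition \ref{p:known} (a), after dilations $u_n$ is locally bounded in $L^\infty\cap W^{1,2}$ on the connected set $K_\infty\setminus S$. After translations, $f_n$ is then locally bounded in $W^{2,2}$ there.

By \eqref{eq:mono}, for small $\rho$ the image of $f_n$ meets at most $C\rho^{-2}$ cubes of a grid of side $\rho$ in the unit ball. It therefore misses a fixed ball. We invert in this ball and keep the name $f_n$. The local bounds persist, and the images are now uniformly bounded. Their areas are bounded too, again by \eqref{eq:mono}.

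Hence $f_n$ converges weakly in $W^{2,2}_{\rm loc}(K_\infty\setminus S)$ to a map $f$ which is locally a conformal weak immersion. It has finite area, $\int|A|^2d\sigma<\infty$, and $W(f)\le\lim W(f_n)<12\pi$. Proposition \ref{p:known} (b) applies at the points of $S$ and at the ends of $K_\infty$, and shows that all multiplicities are $1$ or $2$.

\medskip\noindent{\bf Step 2:} {\sl There is no branching at $S$.} A small circle around a point of $S$ bounds a disk in $K_n$. It is untwisted for $f_n$ by Lemma \ref{l:twist}, and hence for $f$. By \eqref{eq:parity} the multiplicity is $1$, so $f$ is a weak immersion across $S$.

\medskip\noindent{\bf Step 3:} {\sl $K_\infty$ is not a M\"obius strip.} Otherwise the circles around its end would bound M\"obius bands, and the end would have multiplicity $1$ as in Step 2. Then $f$ would be a weak immersion of the projective plane with $W(f)<12\pi$. Its mollifications would contradict Proposition \ref{p:lower}.

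\medskip\noindent{\bf Step 4:} {\sl $K_\infty$ is not a cylinder.} Suppose it is. The circles $\{x=\text{const}\}$ are twisted, so both ends have multiplicity $2$. In particular $W(f)\ge8\pi$. The images $P_\pm$ of the ends are distinct, since otherwise $W(f)\ge16\pi$.

For large $L$, consider the annulus $\Sigma_n'=K_n\setminus\{|x|<L\}$. For almost every $L$, along a subsequence, its two boundary curves converge uniformly and in length to $f(\{x=\pm L\})$. As $L\to\infty$ the latter curves shrink to $P_\pm$, and their lengths tend to zero. Being connected, $f_n(\Sigma_n')$ contains a point at distance at least $\frac12|P_+-P_-|$ from both $P_+$ and $P_-$. Applying \eqref{eq:monob} at this point, we get
\[
\lim_nW(f_n)\ge W(f|_{\{|x|<L\}})+4\pi-o_L(1).
\]
Letting $L\to\infty$ gives $\lim_n W(f_n)\ge12\pi$, a contradiction.

So $K_\infty$ is a Klein bottle, and $f$ is twisted because the type passes to weak limits.
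\end{proof}

\section{Proof of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:1}}

Part (ii) follows from Propositions \ref{p:lower} and \ref{p:eight}.

For part (i), let $h=2m+1$. Collect the rescaled quantities of Lemmas \ref{l:base} and \ref{l:neck} into a continuous map $\Psi_r:\mathcal B\to\R^{4m+5}$. By \eqref{eq:Theta}, the zeros of $\Psi_r$ are exactly the solutions of \eqref{eq:P1}--\eqref{eq:P2}. As $r\to0$, $\Psi_r$ converges uniformly to a smooth map $\Psi_0$. Up to non-zero constant factors, the components of $\Psi_0$ are
\[
\alpha_1-\alpha_2,\quad \alpha_2-\alpha_3,\quad \Re(\alpha_2+\alpha_3);\qquad
\Re\nu_j-\nu_*,\quad \Im\nu_j,\quad \Im q_j;\qquad \Re(\nu_jF_j).
\]
The first group is an invertible real-linear function of $\alpha\in\R\times\C^2$. The second group consists of coordinates for the variables $\nu$ and $\Im q$. Where it vanishes, we use $\Re(12i\theta)=-6\sqrt3=-4s\nu_*$ to find
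\[
\Re(\nu_jF_j)=-\nu_*^2\Big(4sq_j-\sum_{l\ne j}\frac1{q_j-q_l}\Big)=-\nu_*^2\,\frac{\partial V}{\partial q_j}(q).
\]
Hence $\Psi_0(\xi^0)=0$. Moreover $d\Psi_0(\xi^0)$ is block triangular, and it is invertible because the Hessian of $V$ is positive definite.

Shrinking $\mathcal B$ if necessary, $\xi^0$ is the only zero of $\Psi_0$ and $\deg(\Psi_0,\mathcal B,0)=\pm1$. By uniform convergence, $\Psi_r$ has a zero in $\mathcal B$ for every small $r$. Proposition \ref{p:red} provides a complete minimal immersion of $N_h$ minus three points with embedded planar ends. We translate it so that it omits the origin. By Lemma \ref{l:inv}, its inversion is a real-analytic immersion of $N_h$ with energy $12\pi$. By Proposition \ref{p:lower}, it is a minimizer. \hfill$\Box$

\begin{rem}[Proof of Remark \ref{r:many}]\label{r:pfmany}
Let $m\ge1$. The annulus $\{2|\e_1|<|\zeta-p_1|<c\tau\}\subset\Omega$ does not separate $\widetilde\Sigma$, and its modulus tends to infinity as $r\to0$. The minimizers above therefore realize infinitely many conformal structures on $N_h$.
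\end{rem}

\subsection{Proof of Theorem \ref{t:2}}

The statement on untwisted Klein bottles follows from Propositions \ref{p:lower} and \ref{p:eight}.

Lawson's surface $\tau_{2,1}$ is the minimal immersion of $K(\pi,2\pi)$ into $S^3\subset\C^2$ given by
\[
(x,y)\mapsto(e^{2ix}\cos y,\ e^{ix}\sin y).
\]
The Willmore energy of a stereographic image equals its area in $S^3$. By the Cauchy-Schwarz inequality,
\[
W(\tau_{2,1})=\pi\int_0^{2\pi}\sqrt{1+3\cos^2y}\;dy\le\sqrt{10}\,\pi^2<10\pi .
\]
The curve $\{x=0\}$ is a great circle, with constant normal plane $i\R^2$. Framed by a constant normal vector it bounds a hemisphere, so that framing is untwisted. The transverse field $\partial_x=(2i\cos y,i\sin y)$ of $\tau_{2,1}$ makes one full turn in the normal plane. Hence $\tau_{2,1}$ is twisted.

The infimum among twisted Klein bottles is thus below the degeneration level $12\pi$. Applying Proposition \ref{p:twelve} to a minimizing sequence, we obtain a twisted conformal weak immersion $f$ whose energy is at most the infimum. By mollification, no twisted weak immersion has energy below the infimum. For smooth $\varphi$ and small $t$, the map $f+t\varphi$ is again a twisted weak immersion, so $f$ is a critical point of $W$. It is smooth by Proposition \ref{p:known} (c), and $W(f)>8\pi$ by Proposition \ref{p:lower}. \hfill$\Box$

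\end{document}
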